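\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{examples}{Examples}[section]
\newtheorem{assumption}{Assumption}[section]

\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\vv}{\mathbf v}

\begin{document}

\title[Hodge theory on metric manifolds]{Closable exterior derivative and Hodge theory on Ahlfors regular metric manifolds}
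\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hinz and Teplyaev showed that the exterior derivative on a metric measure space need not be closable, even if the space is Ahlfors regular and satisfies a Poincar\'e inequality. We prove that a quantitative topological hypothesis restores the classical theory in all degrees. On every closed oriented topological $n$-manifold with an Ahlfors $n$-regular, linearly locally contractible metric, the exterior derivative is closable, differential forms satisfy scale invariant Sobolev--Poincar\'e inequalities, and the de Rham and Hodge theorems hold. The $i$-th positive eigenvalue of the Hodge Laplacian is comparable to $i^{2/n}$, with constants depending only on the data. Neither Lipschitz charts nor curvature bounds are assumed. As an application we obtain a uniform spectral gap, on forms of every degree, for Riemannian manifolds with sectional curvature and volume bounded below and diameter bounded above.

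\tableofcontents
\end{abstract}
\maketitle

\section{Introduction}

First order calculus is available on a wide range of non-smooth spaces. A strongly local Dirichlet form, or a doubling measure with a Poincar\'e inequality, determines measurable cotangent spaces and a closed derivation that takes functions to $1$-forms \cite{Cheeger,CS03,Hino10}. Exterior powers provide forms of higher degree, and there is only one candidate for their exterior derivative. Hodge theory and the equations of electromagnetism require this candidate to be a closable operator with good estimates. Hinz and Teplyaev \cite{HT18}, continuing \cite{HT15}, found that it can fail to be one. On certain Sierpinski carpets of positive area the adjoint of the curl has trivial domain. By \cite{MTW} these carpets are Ahlfors $2$-regular and satisfy a Poincar\'e inequality. So volume growth and estimates for functions do not control forms of higher degree.

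Here we show that topology does, provided it is controlled at every scale. We consider closed oriented topological $n$-manifolds with a metric in which balls of radius $r$ have measure comparable to $r^n$ and can be contracted inside concentric balls of comparable radius, see Assumption \ref{A:main}. Semmes \cite{Se96a} proved that functions on such spaces satisfy a Poincar\'e inequality. Theorem \ref{T:main} extends his theorem to differential forms of every degree. It states that the exterior derivative is closable in $L^p$, that Sobolev--Poincar\'e inequalities hold on all small balls and on the whole space, and that the resulting complex computes the real cohomology of the manifold. Theorem \ref{T:hodge} gives the Hodge decomposition, the discreteness of the spectrum of the Hodge Laplacian, and two-sided bounds for all of its positive eigenvalues.

For Lipschitz manifolds, Hodge theory is due to Teleman \cite{Te83}. There the local estimates can be imported from Euclidean space, where explicit homotopy operators exist \cite{IL93}. Our spaces need not have bi-Lipschitz or even quasisymmetric charts, and the contractions in the hypothesis are merely continuous. Under curvature assumptions, Hodge Laplacians on singular spaces have been constructed by Gigli \cite{Gi18} and by Lott \cite{Lo18}. No curvature enters our hypotheses.

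Since the constants depend only on the data, the results also have consequences for smooth manifolds. Colbois and Courtois \cite{CC90} proved that the first positive eigenvalue of the Hodge Laplacian is bounded below in terms of the dimension, the diameter, a lower volume bound and a two-sided bound for the sectional curvature. Explicit estimates under two-sided bounds are given in \cite{CT97,Ma08}. Lott \cite{Lo04} raised the problem of removing the upper curvature bound. More recently Honda and Mondino \cite{HM25} treated $1$-forms on four-manifolds with two-sided Ricci bounds. Corollary \ref{C:curv} removes the upper bound in all dimensions and all degrees. In dimension three a lower Ricci bound suffices.

Everything follows from one homotopy formula, Proposition \ref{P:homotopy}. In the classical approach of Weil and Whitney \cite{We52,Wh57} one integrates a form over simplices and interpolates the resulting cochain. We have no rectifiable simplices at our disposal. We replace each simplex by a Lipschitz form of complementary degree, whose existence comes from Poincar\'e duality. Its size is controlled because, at a given place and scale, only finitely many combinatorial configurations can occur. The resulting smoothing operators converge to the identity for an algebraic reason: they commute with $d$, fix the constants, and asymptotically commute with multiplication by functions. The use of duality and quantitative contractibility to produce kernels is inspired by \cite{Se96a}. The smoothing operators resemble the cochain projections of finite element theory \cite{FW14}.

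One ingredient is close to existing work. Fundamental cycles and Stokes' formula on metric manifolds were studied in \cite{HR02,HS02} for subsets of Euclidean space, and by Basso, Marti and Wenger \cite{BMW} and Marti and Soultanis \cite{MS} in the language of metric currents. Closability follows quickly once such a cycle is known to be nondegenerate. Section \ref{S:stokes} contains a direct construction that suits our purposes and needs no smooth structure. The main new points are the homotopy formula and its consequences.

Balls $B(x,r)$ are open. The letter $C$ denotes constants that may change from line to line and depend only on the numbers $n$ and $L$ in Assumption \ref{A:main}, unless further parameters are indicated. A scale is called \emph{small} if it is at most $1/C$.

\section{Differential forms on metric manifolds}\label{S:main}

Let $n\geq2$ and let $X$ be a compact connected oriented topological $n$-manifold without boundary. Let $\varrho$ be a metric that induces its topology, normalized so that $\diam X=1$, and let $\mu$ be a Borel measure on $X$.

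\begin{assumption}\label{A:main}
There is a constant $L\geq n$ such that for all $x\in X$:
\begin{enumerate}[label=(\roman*)]
\item $L^{-1}r^n\leq\mu(B(x,r))\leq Lr^n$ for $0<r\leq1$;
\item for $0<r\leq1/L$ the ball $B(x,r)$ can be contracted to a point inside $B(x,Lr)$.
\end{enumerate}
\end{assumption}

\begin{examples}
Closed connected oriented Lipschitz manifolds satisfy the assumption. So do the polyhedral metrics on $S^5$ that come from double suspensions of homology spheres, which are not locally bi-Lipschitz equivalent to $\R^5$ \cite{SS79}. Semmes \cite{Se96b} constructed three-dimensional examples without quasisymmetric parametrizations, and Laakso \cite{La02} constructed two-dimensional ones without bi-Lipschitz embeddings into any Euclidean space. The carpets of \cite{HT18} satisfy (i) with $n=2$, but they are not manifolds and violate (ii).
\end{examples}

For a Lipschitz function $f$ put $\Lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\varrho(x,y)$. By \cite[Theorem B.10]{Se96a}, the space $(X,\varrho,\mu)$ satisfies a $(1,1)$-Poincar\'e inequality. Cheeger's theorem \cite[Section 4]{Cheeger} then provides a measurable field of normed spaces $\HH_x$ and a linear map $f\mapsto df$ from Lipschitz functions to bounded sections, with the following properties. The Leibniz rule holds, and the norm of $df(x)$ equals $\Lip f(x)$ almost everywhere. Almost all of $X$ is covered by countably many Borel sets $U$, each with Lipschitz functions $\varphi_1,\dots,\varphi_N$ on $X$ whose differentials form a basis of $\HH_x$ for $x\in U$. The number $N$ does not exceed the Hausdorff dimension \cite{DMR}, so $N\leq n$. We use these cited results only to set up the following definitions.

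Fix a measurable field of scalar products on the spaces $\HH_x$ such that
\[
L^{-1}\Lip f\leq|df|\leq L\Lip f\qquad\text{almost everywhere.}
\]
John's ellipsoid gives one choice. The closure of $\mathcal E(f)=\int_X|df|^2d\mu$ is a strongly local regular Dirichlet form, and the $\HH_x$ are its cotangent spaces in the sense of \cite{HT18}. Let $L^p\Lambda^k$ be the space of $p$-integrable sections of $\Lambda^k\HH_x$. The space $\A^k$ of \emph{Lipschitz $k$-forms} is the span of the forms $f_0\,df_1\wedge\dots\wedge df_k$ with Lipschitz $f_i$. It is dense in $L^p\Lambda^k$ for $p<\infty$, since an element of the dual space that annihilates it vanishes on every set $U$. We wish to define
\begin{equation}\label{E:d}
d(f_0\,df_1\wedge\dots\wedge df_k)=df_0\wedge df_1\wedge\dots\wedge df_k.
\end{equation}
For $n=2$ and $k=1$ this is the curl.

Call a pair of exponents $(p,q)$ \emph{admissible} if $1\leq p<\infty$, $p\leq q\leq\infty$ and $\frac1p-\frac1q<\frac1n$, or if $1<p<n$ and $\frac1p-\frac1q=\frac1n$.

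\begin{theorem}\label{T:main}
Let Assumption \ref{A:main} hold, let $0\leq k\leq n$ and let $(p,q)$ be admissible. The constants below depend only on $n,L,p,q$.
\begin{enumerate}[label=(\roman*)]
\item We have $\dim\HH_x=n$ almost everywhere. Formula \eqref{E:d} defines a linear operator $d:\A^k\to\A^{k+1}$, which is closable as an operator from $L^p\Lambda^k$ to $L^p\Lambda^{k+1}$. We write $\D_p^k$ for the domain of its closure.
\item For $\omega\in\D_p^k$, $x\in X$ and $0<r\leq1/C$ there is $\beta\in\D_p^{k-1}$ such that
\begin{equation}\label{E:local}
\|\omega-d\beta\|_{L^q(B(x,r))}\leq C\,r^{1+\frac nq-\frac np}\,\|d\omega\|_{L^p(B(x,Cr))}.
\end{equation}
For $k=0$ the form $d\beta$ is to be replaced by a constant.
\item For $\omega\in\D_p^k$ there is $\eta\in\D_p^k$ with $d\eta=0$ and $\|\omega-\eta\|_{L^q}\leq C\|d\omega\|_{L^p}$.
\item The cohomology of the complex $(\D_p^*,d)$ is isomorphic to $H^*(X;\R)$.
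\end{enumerate}
\end{theorem}

For $p=2$ let $d^*$ be the adjoint of the closed operator $d$, and let $\Delta_k=dd^*+d^*d$ be the Hodge Laplacian on $L^2\Lambda^k$.

\begin{theorem}\label{T:hodge}
Let Assumption \ref{A:main} hold and let $0\leq k\leq n$. Then $\Delta_k$ has compact resolvent, its kernel is isomorphic to $H^k(X;\R)$, and
\[
L^2\Lambda^k=\im d\oplus\ker\Delta_k\oplus\im d^*.
\]
The positive eigenvalues $\lambda^k_1\leq\lambda^k_2\leq\dots$ of $\Delta_k$, repeated according to multiplicity, satisfy
\[
C^{-1}i^{2/n}\leq\lambda_i^k\leq C\,i^{2/n},\qquad i\geq1,
\]
where $C$ depends only on $n$ and $L$.
\end{theorem}

On a closed Riemannian manifold we use the Riemannian distance, volume and scalar products. Then $\A^k$ contains the smooth forms and lies in the usual domain of $d$, so $\Delta_k$ is the usual Hodge Laplacian.

\begin{corollary}\label{C:curv}
For $n\geq2$ and $D,v>0$ there is $c=c(n,D,v)>0$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold with $\diam M\leq D$ and $\operatorname{vol}M\geq v$. Suppose that $\sec_M\geq-1$, or that $n=3$ and $\operatorname{Ric}_M\geq-2$. Then the positive eigenvalues of the Hodge Laplacian of $M$ satisfy
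\[
\lambda_i^k\geq c\,i^{2/n},\qquad i\geq1,\quad0\leq k\leq n.
\]
\end{corollary}

\begin{proof}
Eigenforms pull back to the oriented double cover, which satisfies the same hypotheses with $3D$ in place of $D$. So we may assume that $M$ is oriented. The Bishop--Gromov inequality bounds $\diam M$ from below and shows that balls of radius $r\leq\diam M$ have volume comparable to $r^n$. There are also $r_*,R>0$, depending only on $n,D,v$, such that for $r\leq r_*$ every ball $B(x,r)$ is contractible in $B(x,Rr)$. This is due to Grove and Petersen \cite{GP88} in the first case and to Zhu \cite{Zh93} in the second, see also \cite{BPS}. After rescaling, Assumption \ref{A:main} holds with $L=L(n,D,v)$, and Theorem \ref{T:hodge} applies.
\end{proof}

\begin{remark}
A hypothesis like Assumption \ref{A:main} (ii) is necessary for \eqref{E:local}. Applied to closed forms, that inequality shows that the restriction $H^k(B(x,2Cr);\R)\to H^k(B(x,r);\R)$ vanishes for $k\geq1$. Our constants come from a finiteness argument, and we do not compute them. We also do not prove an exact Weyl law.
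\end{remark}

\section{Cochains at a finite scale}\label{S:cochains}

For $s>0$ let $C_k(s)$ be the real vector space whose basis consists of the ordered tuples $\sigma=(x_0,\dots,x_k)$ of points of $X$ with $\diam\sigma\leq s$. Let $\partial$ be the usual boundary operator. The dual space is $C^k(s)$, with coboundary $\delta c=c\circ\partial$, and $C^{-1}(s)=0$. We put $\|c\|=\sup_\sigma|c(\sigma)|$, and we restrict cochains to smaller scales without comment. A cochain is \emph{carried by} $A\subset X$ if it vanishes on every tuple that has no entry in $A$. This property is preserved by $\delta$. If only tuples from a subset $V$ are allowed, we write $C^k(V,s)$. Only degrees $k\leq n+1$ will matter.

A singular chain is \emph{$s$-small} if the images of its simplices have diameter at most $s$. Passing to vertices is a chain map $\vv$ from $s$-small chains to $C_*(s)$. Subdivision gives a chain map $\Sd$ from all singular chains to $s$-small chains. It fixes $s$-small chains, does not enlarge supports, and is a homotopy inverse of the inclusion \cite[Proposition 2.21 and its proof]{Ha02}. For a cocycle $c\in C^n(s)$ put
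\[
c[X]=c(\vv z),
\]
where $z$ is an $s$-small cycle representing the fundamental class. This number does not depend on $z$ and does not change under restriction. It is zero for coboundaries, and it is an integer if $c$ has integer values.

A \emph{$t$-net} is a maximal subset $V\subset X$ with mutual distances at least $t$. A \emph{projection} to $V$ is a map $\pi:X\to V$ that moves points by at most $t$. It induces a chain map $\pi_*$. By Assumption \ref{A:main} (i), a ball of radius $Rt$, $R\geq1$, contains at most $CR^n$ points of a $t$-net. Equations between cochains on a net, carried by such a ball and of scale comparable to $t$, are therefore linear systems of bounded size with bounded integer coefficients. Only finitely many such matrices exist, which gives the following principle.

\begin{enumerate}
\item[(F)] If a system of this kind is solvable, it has a solution whose norm is at most a constant times the norm of the right hand side. The integer solutions of the homogeneous system have a basis of bounded norm.
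\end{enumerate}

\begin{lemma}\label{L:cone}
Let $t\geq0$ and let $\Phi:C_*(s)\to C_*(s+2t)$ be a chain map that preserves the sum of the coefficients of $0$-chains. Suppose that $\Phi\sigma$ has $\ell^1$-norm at most one and involves only points within distance $t$ of the entries of $\sigma$. If $c\in C^k(s+2t)$ is a cocycle, $k\leq n$, then
\[
c-c\circ\Phi=\delta b\quad\text{in }C^k(s),\qquad\|b\|\leq C\|c\|.
\]
If $c$ is carried by $B(x,r)$, then $b$ and $c\circ\Phi$ are carried by $B(x,r+t)$. If $k=n$, then $(c\circ\Phi)[X]=c[X]$.
\end{lemma}

\begin{proof}
Define $P\sigma$ by induction on the degree, by adding $x_0$ as a first entry to all tuples in the cycle $\sigma-\Phi\sigma-P\partial\sigma$. Then $\partial P+P\partial=\mathrm{id}-\Phi$. The chain $P\sigma$ has bounded $\ell^1$-norm and involves only points within distance $t$ of the entries of $\sigma$. Take $b=c\circ P$.
\end{proof}

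The lemma applies to projections and, with $t=0$, to antisymmetrization. The next lemma contains all the topology that we need.

\begin{lemma}\label{L:top}
For every $R\geq1$ there is $M=M(n,L,R)$ such that the following holds for $x\in X$ and $0<s\leq1/M$.
\begin{enumerate}[label=(\alph*)]
\item Let $c\in C^m(s)$, $0\leq m\leq n$, be a cocycle carried by $B(x,Rs)$. If $m=n$, assume that $c[X]=0$. Then $c=\delta b$ in $C^m(s/M)$, where $b$ is carried by $B(x,Ms)$ and $\|b\|\leq M\|c\|$.
\item There is an alternating cocycle $c\in C^n(s)$, carried by $B(x,Ms)$, with $c[X]=1$ and $\|c\|\leq M$.
\item Every cocycle $c\in C^n(s)$ carried by $B(x,Rs)$ satisfies $|c[X]|\leq M\|c\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants may depend on $R$. Assumption \ref{A:main} (ii) and induction on $k\leq n+1$ give a constant $M_0=M_0(n,L)\geq1$ with the following property. For small $t$ we can assign to each tuple $\sigma\in C_k(t)$ a singular simplex $\tau(\sigma)$ with vertices $\sigma$ and image in $B(x_0,M_0t)$, compatibly with faces. The same induction, applied to prisms, shows that $\tau(\vv z)$ is homologous to $z$ for every $t$-small $n$-cycle $z$.

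(a) The singular cocycle $\tilde c=c\circ\vv\circ\Sd$ vanishes on simplices that miss $B(x,Rs)$. It thus defines a compactly supported class on $U=B(x,2Rs)$. Let $U'=B(x,2LRs)$. Poincar\'e duality identifies the map $H^m_c(U;\R)\to H^m_c(U';\R)$ with the map $H_{n-m}(U;\R)\to H_{n-m}(U';\R)$, see \cite[Section 3.3]{Ha02}. The latter is zero for $m<n$. For $m=n$ it kills the classes of augmentation zero, and the augmentation of our class is $c[X]=0$. Hence $\tilde c=\delta\tilde b$ for a singular cochain $\tilde b$ that vanishes on simplices missing $U'$.

Put $s_1=s/(2M_0)$ and $b_1=\tilde b\circ\tau\in C^{m-1}(s_1)$. The simplices $\tau(\sigma)$ are $s$-small, so $\delta b_1=c$ in $C^m(s_1)$. Moreover $b_1$ is carried by $B'=B(x,(2LR+1)s)$.

We have no bound for $b_1$, so we discretize. Let $V$ be an $s_1/3$-net with projection $\pi$. The equation $\delta b=c$ in $C^m(V,s_1)$ has a solution carried by $B'$. By (F) it has such a solution $b_2$ with $\|b_2\|\leq C\|c\|$. Then $\delta(b_2\circ\pi_*)=c\circ\pi_*$ in $C^m(s_1/3)$. Adding the primitive of $c-c\circ\pi_*$ from Lemma \ref{L:cone} proves (a).

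(b) Let $V$ be a $t$-net with projection $\pi$, and let $R_1=3\max(R,M_0)$. Let $Z$ be the group of integer valued cocycles in $C^n(V,3t)$ that are carried by $B(x,R_1t)$. Its real span $Z_\R$ consists of all real cocycles with these properties. Define a linear functional on $Z_\R$ by
\[
\ell(c)=(c\circ\pi_*)[X].
\]
Then $\ell(Z)\subset\Z$, and we claim that equality holds. Choose an integral singular cocycle $\tilde c$ that vanishes on simplices missing the point $x$ and has value $1$ on the fundamental class. Then $\tilde c\circ\tau\in C^n(3t)$ is carried by $B(x,3M_0t)$, and $(\tilde c\circ\tau)[X]=1$. By Lemma \ref{L:cone} its restriction to $V$ is an element of $Z$ on which $\ell$ equals $1$.

By (F) the group $Z$ has a basis of bounded norm. Some element $c_0$ of this basis has $|\ell(c_0)|\geq1$. For $t=s$ the antisymmetrization of $c_0\circ\pi_*/\ell(c_0)$ has the properties in (b).

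(c) Take $t=s/3$. Let $M_1\geq R_1+1$ be a constant for which (a) holds with $R_1+1$ in place of $R$, and let $V'$ be a $t/(3M_1)$-net. For $c\in Z_\R$ we have $\ell(c)=0$ if and only if the restriction of $c\circ\pi_*$ to $C^n(V',t/M_1)$ is the coboundary of a cochain carried by $B(x,M_1t)$. Indeed, one implication is (a), and the other follows from Lemma \ref{L:cone} applied to a projection to $V'$.

This describes $\ker\ell$ by a linear system of bounded size with bounded integer coefficients. So, after numbering the coordinates, there are only finitely many possibilities for the pair $(Z,\ker\ell)$. A homomorphism from $Z$ onto $\Z$ is determined up to sign by its kernel. Hence $|\ell(c)|\leq C\|c\|$ on $Z_\R$. If $c$ is as in (c), its restriction $c|_V$ belongs to $Z_\R$, and $c[X]=\ell(c|_V)$ by Lemma \ref{L:cone}.
\end{proof}

We also need a quantitative form of the theorem of Le Donne and Rajala \cite{LR15} that the Nagata dimension is at most the Assouad dimension. We include a short proof.

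\begin{lemma}\label{L:nagata}
There is $\varepsilon=\varepsilon(n,L)\in(0,\frac12]$ such that for every $s$-net $V$, $s\leq1$, there is a map $\pi:X\to V$ that moves points by at most $2s$ and takes at most $n+1$ values on each set of diameter at most $\varepsilon s$.
\end{lemma}

\begin{proof}
Order $V$ and choose independent radii $t_v$, uniformly distributed in $[s,2s]$. Let $\pi(x)$ be the first $v$ with $\varrho(x,v)\leq t_v$. Let $Y$ be an $\varepsilon s$-net. Every set of diameter at most $\varepsilon s$ lies in a ball $B(y,2\varepsilon s)$ with $y\in Y$. Say that $v$ \emph{cuts} $y$ if $|\varrho(y,v)-t_v|\leq2\varepsilon s$. This has probability at most $4\varepsilon$ and is possible for at most $C$ points $v$. Among the values of $\pi$ on $B(y,2\varepsilon s)$, at most one does not cut $y$. So it suffices that no $y$ is cut $n+1$ times.

For $w\in V$ let $E_w$ be the event that some $y\in Y\cap B(w,s)$ is cut $n+1$ times. Its probability is at most $C\varepsilon^{-n}\varepsilon^{n+1}=C\varepsilon$. It depends only on the radii $t_v$ with $\varrho(v,w)\leq4s$, so it is independent of the family of all but $C$ of the other events. For small $\varepsilon$ the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} shows that with positive probability no $E_w$ occurs.
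\end{proof}

\section{Integration, Stokes' formula and closability}\label{S:stokes}

Put $r_j=2^{-j}$ and fix an $r_j$-net $V_j$ for each $j\geq0$. We regard the sets $V_j$ as disjoint. Normalizing the functions $(2r_j-\varrho(\cdot,v))_+$ gives a partition of unity $(\chi_v)_{v\in V_j}$ with Lipschitz constants at most $C/r_j$. For $c\in C^k(V_j,4r_j)$ define the \emph{Whitney form}
\begin{equation}\label{E:whitney}
W_jc=\sum c(v_0,\dots,v_k)\,\chi_{v_0}\,d\chi_{v_1}\wedge\dots\wedge d\chi_{v_k}\in\A^k.
\end{equation}
At almost every point $x$ only the vertices within distance $2r_j$ of $x$ contribute, and all tuples of such vertices occur in the sum.

\begin{proposition}\label{P:stokes}
There is a measurable field $\xi$ of linear functionals on $\Lambda^n\HH_x$, with $C^{-1}\leq|\xi|\leq C$ almost everywhere, such that the integral $\int\alpha:=\int_X\xi(\alpha)\,d\mu$ of $n$-forms has the following properties. For all Lipschitz functions $f_i$,
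\begin{equation}\label{E:stokes}
\int df_1\wedge\dots\wedge df_n=0,
\end{equation}
and for every alternating cocycle $c\in C^n(5r_j)$,
\begin{equation}\label{E:degree}
\int W_jc=c[X].
\end{equation}
\end{proposition}

\begin{proof}
\emph{Discrete fundamental cycles.} For small $s$ take $V$ and $\pi$ as in Lemma \ref{L:nagata}. Order each $(n+1)$-element subset of $V$ of diameter at most $5s$ as a tuple $\sigma=(x_0,\dots,x_n)$. Let $\sigma^*$ be the alternating cochain that equals $1$ on $\sigma$ and vanishes except on the permutations of $\sigma$. The cochain $\sigma^*\circ\pi_*\in C^n(\varepsilon s)$ is a cocycle, because $\delta\sigma^*$ is alternating and $\pi$ takes at most $n+1$ values on the tuples in question. It is carried by $B(x_0,3s)$. By Lemma \ref{L:top} (c) the numbers $m_\sigma=(\sigma^*\circ\pi_*)[X]$ satisfy $|m_\sigma|\leq C$. If $c\in C^n(5s)$ is an alternating cocycle, then $c\circ\pi_*=\sum_\sigma c(\sigma)\,\sigma^*\circ\pi_*$ in $C^n(\varepsilon s)$. Lemma \ref{L:cone} gives
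\begin{equation}\label{E:discrete}
\sum_\sigma m_\sigma c(\sigma)=c[X].
\end{equation}

\emph{The limit.} For continuous $g$ and Lipschitz $f_1,\dots,f_n$ put
\[
F_s(g,f_1,\dots,f_n)=\frac1{n!}\sum_\sigma m_\sigma\,g(x_0)\det\big(f_a(x_b)-f_a(x_0)\big)_{a,b=1}^n.
\]
The balls $B(v,s/2)$, $v\in V$, are disjoint, and each $v$ is the first entry of at most $C$ tuples $\sigma$. Therefore
\[
|F_s(g,f_1,\dots,f_n)|\leq C\int_X\sup_{B(y,s)}|g|\ \prod_{a=1}^n\frac{\sup_{B(y,6s)}|f_a-f_a(y)|}{s}\,d\mu(y).
\]
Let $F$ be the limit of $F_s$ along a fixed nonprincipal ultrafilter on the scales $s=2^{-i}$. By Fatou's lemma, $|F(g,f_1,\dots,f_n)|\leq C\int_X|g|\prod_a|df_a|\,d\mu$. Hence
\[
F(g,f_1,\dots,f_n)=\int_Xg\,J(f_1,\dots,f_n)\,d\mu,\qquad|J(f_1,\dots,f_n)|\leq C\prod_a|df_a|\ \text{ a.e.},
\]
where $J$ is multilinear and alternating with values in $L^\infty$.

On a set $U$ with coordinates $\varphi_1,\dots,\varphi_N$ define $\xi$ by the values of $J$ on $n$-tuples of coordinates. Then $J(f_1,\dots,f_n)=\xi(df_1\wedge\dots\wedge df_n)$ almost everywhere on $U$ if the $f_a$ are rational combinations of the coordinates. These combinations are countable in number and their differentials are dense in each $\HH_x$. The pointwise bound for $J$ thus extends the identity to all Lipschitz $f_a$, and it shows that $|\xi|\leq C$. So $F(g,f_1,\dots,f_n)=\int g\,df_1\wedge\dots\wedge df_n$.

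\emph{The two identities.} As a function of $(x_0,\dots,x_n)$, the determinant in the definition of $F_s$ is the coboundary of $(y_1,\dots,y_n)\mapsto\det(f_a(y_b))$. By \eqref{E:discrete} we get $F_s(1,f_1,\dots,f_n)=0$, which proves \eqref{E:stokes}.

For \eqref{E:degree} consider the chain map $\Phi:C_*(r_j)\to C_*(5r_j)$ given by
\[
\Phi(x_0,\dots,x_k)=\sum_{v_0,\dots,v_k\in V_j}\chi_{v_0}(x_0)\cdots\chi_{v_k}(x_k)\,(v_0,\dots,v_k).
\]
It satisfies the hypotheses of Lemma \ref{L:cone} with $t=2r_j$. Let $5s\leq r_j$. Since $c$ is alternating, for each $\sigma$ we have
\[
\frac1{n!}\sum c(v_0,\dots,v_n)\,\chi_{v_0}(x_0)\det\big(\chi_{v_a}(x_b)-\chi_{v_a}(x_0)\big)_{a,b=1}^n=(c\circ\Phi)(\sigma),
\]
where the sum runs over the tuples in $V_j$ of diameter at most $5r_j$. Multiply by $m_\sigma$ and sum over $\sigma$. By \eqref{E:discrete} and Lemma \ref{L:cone} the right hand side gives $c[X]$. The left hand side converges to $\int W_jc$.

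\emph{The lower bound.} Let $x\in X$, let $r_j$ be small, and take $c$ from Lemma \ref{L:top} (b) with $s=5r_j$. The form $W_jc$ has integral $1$, is bounded by $Cr_j^{-n}$, and vanishes outside $B(x,Cr_j)$. Thus $\int_{B(x,Cr_j)}|\xi|\,d\mu\geq r_j^n/C$. Lebesgue's differentiation theorem yields $|\xi|\geq1/C$ almost everywhere.
\end{proof}

Since $\xi\neq0$ and $\dim\HH_x\leq n$, we have $\dim\HH_x=n$ almost everywhere. Consequently the pairing $(\omega,\eta)\mapsto\int\omega\wedge\eta$ identifies the dual of $L^p\Lambda^k$, $p<\infty$, with $L^{p'}\Lambda^{n-k}$, up to constants in the norms. An integrable $k$-form that pairs to zero with all of $\A^{n-k}$ vanishes.

Let $\omega=f_0\,df_1\wedge\dots\wedge df_k$ and $\eta=g_0\,dg_1\wedge\dots\wedge dg_{n-k-1}$, and let $d\omega$ and $d\eta$ be given by \eqref{E:d}. Applying \eqref{E:stokes} to the functions $f_0g_0,f_1,\dots,f_k,g_1,\dots,g_{n-k-1}$ gives
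\begin{equation}\label{E:weak}
\int d\omega\wedge\eta=(-1)^{k+1}\int\omega\wedge d\eta.
\end{equation}
If a sum of such forms $\omega$ vanishes, then \eqref{E:weak} shows that the sum of their derivatives vanishes. So $d$ is well defined, and $(\A^*,d)$ is a differential graded algebra.

We say that an integrable $k$-form $\omega$ has the \emph{weak derivative} $d\omega\in L^1\Lambda^{k+1}$ if \eqref{E:weak} holds for all $\eta\in\A^{n-k-1}$. For $k=n$ we put $d\omega=0$. The weak derivative is unique, it is local, and its graph is weakly closed. In particular $d$ is closable in every $L^p$, $1\leq p<\infty$. This proves Theorem \ref{T:main} (i).

\section{Diffuse simplices and a homotopy formula}\label{S:homotopy}

Let $\Sigma_j$ be the set of tuples with entries in $V_j\cup V_{j+1}$ and diameter at most $8r_j$. A cochain in $C^k(8r_j)$ can be evaluated on $\Sigma_j$. For a $k$-cochain $c$ on $\Sigma_j$ both $W_jc$ and $W_{j+1}c$ are defined. Since $\sum_v\chi_v=1$ and $\sum_vd\chi_v=0$, only the term that omits the first vertex survives in $W_j\delta c$. This gives
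\begin{equation}\label{E:dW}
dW_jc=W_j\delta c.
\end{equation}
Now use in \eqref{E:whitney} the partition of unity on $[0,1]\times X$ that consists of the functions $(1-t)\chi_v$, $v\in V_j$, and $t\chi_v$, $v\in V_{j+1}$. The result has the form $\alpha_t+dt\wedge\beta_t$, where $\alpha_t$ and $\beta_t$ are polynomials in $t$ with coefficients in $\A^*$. Put $H_jc=\int_0^1\beta_t\,dt\in\A^{k-1}$. Identity \eqref{E:dW} holds for this partition too, and integrating its $dt$-component gives
\begin{equation}\label{E:dH}
W_{j+1}c-W_jc=dH_jc+H_j\delta c.
\end{equation}
For almost every $x$ we have
\begin{equation}\label{E:WHbound}
|W_jc(x)|+r_j^{-1}|H_jc(x)|\leq Cr_j^{-k}\max|c(\sigma)|,
\end{equation}
where the maximum is over the tuples in $\Sigma_j$ whose entries lie within distance $2r_j$ of $x$.

Let $\Sigma=\bigcup_{j\geq j_0}\Sigma_j$, where $j_0=j_0(n,L)$ will be fixed in the next proof. The \emph{level} of $\sigma\in\Sigma$ is the smallest $j$ such that $\sigma$ has an entry in $V_j$. If $\sigma$ has level $j$, then $\diam\sigma\leq16r_j$, and its faces have level $j$ or $j+1$. A face of level $j+1$ has all its entries in $V_{j+1}$.

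The following forms replace the simplices of a triangulation.

\begin{lemma}\label{L:diffuse}
To each $\sigma=(v_0,\dots,v_k)\in\Sigma$ with $k\leq n+1$ one can assign a form $\phi(\sigma)\in\A^{n-k}$, where $\A^{-1}=0$, such that the following holds. If $\sigma$ has level $j$, then $\phi(\sigma)$ vanishes outside $B(v_0,Cr_j)$ and $|\phi(\sigma)|\leq Cr_j^{k-n}$. Moreover
\[
\int\phi(v_0)=1\quad\text{for }k=0,\qquad d\phi(\sigma)=\phi(\partial\sigma)\quad\text{for }k\geq1.
\]
\end{lemma}

\begin{proof}
We first construct cochains. By induction on $k$ we find constants $M_k\geq2M_{k-1}$ and, for $\sigma$ of level $j$, a cochain $u(\sigma)\in C^{n-k}(r_j/M_k)$ carried by $B(v_0,M_kr_j)$, such that
\[
\|u(\sigma)\|\leq M_k,\qquad\delta u(\sigma)=u(\partial\sigma).
\]
Here $\partial\sigma=0$ for $k=0$. For $k=0$ we take from Lemma \ref{L:top} (b) an alternating cocycle with $u(v_0)[X]=1$. For $k\geq1$ the cochain $u(\partial\sigma)$ is a cocycle at scale $r_j/(2M_{k-1})$. It is carried by $B(v_0,(M_{k-1}+16)r_j)$ and has norm at most $(k+1)M_{k-1}$. For $k=1$ it also satisfies $u(\partial\sigma)[X]=0$. So Lemma \ref{L:top} (a) provides $u(\sigma)$. For $k=n+1$ this says that $u(\partial\sigma)=0$. The constants $M_k$ do not depend on $j_0$. We choose $j_0$ so large that all scales in these $n+2$ steps are small enough.

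Fix $m$ with $2^m\geq16M_{n+1}$. For $\sigma$ of level $j$ write $\partial\sigma=\partial'\sigma+\partial''\sigma$, where the two terms collect the faces of level $j$ and of level $j+1$. Define
\[
\phi(\sigma)=W_{j+m}u(\sigma)+H_{j+m}u(\partial''\sigma).
\]
The support and size of $\phi(\sigma)$ are controlled by \eqref{E:WHbound}, and $\int\phi(v_0)=1$ by \eqref{E:degree}. By \eqref{E:dW} and \eqref{E:dH},
\[
d\phi(\sigma)=W_{j+m}u(\partial'\sigma)+W_{j+m+1}u(\partial''\sigma)-H_{j+m}u(\partial\partial''\sigma).
\]
On the other hand, the definition gives
\[
\phi(\partial\sigma)=W_{j+m}u(\partial'\sigma)+H_{j+m}u(\partial''\partial'\sigma)+W_{j+m+1}u(\partial''\sigma).
\]
The part of level $j+1$ in $\partial\partial\sigma=0$ reads $\partial''\partial'\sigma+\partial\partial''\sigma=0$. So the two expressions agree.
\end{proof}

For an integrable $k$-form $\omega$ define a $k$-cochain on $\Sigma$ by
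\[
I\omega(\sigma)=(-1)^{k(k+1)/2}\int\omega\wedge\phi(\sigma).
\]
If $\sigma$ has level $j$, then
\begin{equation}\label{E:Ibound}
|I\omega(\sigma)|\leq Cr_j^{k-n}\int_{B(v_0,Cr_j)}|\omega|\,d\mu.
\end{equation}
If $\omega$ has a weak derivative, then \eqref{E:weak} and Lemma \ref{L:diffuse} give $Id\omega=\delta I\omega$. For $k=n$ both sides vanish. For $j\geq j_0$ we put
\[
S_j=W_jI,\qquad K_j=H_jI,\qquad T_j=\sum_{i\geq j}K_i.
\]
By \eqref{E:WHbound} and \eqref{E:Ibound},
\begin{equation}\label{E:kernel}
|S_j\omega(x)|+r_j^{-1}|K_j\omega(x)|\leq Cr_j^{-n}\int_{B(x,Cr_j)}|\omega|\,d\mu.
\end{equation}
The averaging operator on the right maps $L^p$ to $L^q$, $p\leq q$, with norm at most $Cr_j^{n/q-n/p}$. So the operators $S_j$ are uniformly bounded on every $L^p$, and the series for $T_j$ converges in the operator norm of every $L^p$. For admissible $(p,q)$ we obtain
\begin{equation}\label{E:Tbound}
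\|T_j\omega\|_{L^q}\leq C_{p,q}\,r_j^{1+\frac nq-\frac np}\|\omega\|_{L^p}.
\end{equation}
If $\frac1p-\frac1q<\frac1n$, this follows by summing a geometric series. In the limiting case we use Hedberg's argument \cite{He72}. Splitting the series at a scale $t$ gives $|T_j\omega|\leq C_p(t\,\mathcal M\omega+t^{1-n/p}\|\omega\|_{L^p})$, where $\mathcal M$ is the maximal operator. Optimizing in $t$ and applying the maximal theorem yields \eqref{E:Tbound}.

\begin{proposition}\label{P:homotopy}
Let $1\leq p<\infty$. The domain $\D_p^k$ consists of all $\omega\in L^p\Lambda^k$ that have a weak derivative in $L^p$. For $\omega\in\D_p^k$ and $j\geq j_0$ we have $T_j\omega\in\D_p^{k-1}$ and
\begin{equation}\label{E:homotopy}
\omega=S_j\omega+dT_j\omega+T_jd\omega.
\end{equation}
The operator $S_j$ takes values in $\A^k$ and has rank at most $Cr_j^{-n}$.
\end{proposition}

\begin{proof}
The last statement is clear from \eqref{E:whitney}. If $\omega$ has a weak derivative, then \eqref{E:dW} and \eqref{E:dH} give
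\begin{equation}\label{E:step}
dS_j\omega=S_jd\omega,\qquad S_{j+1}\omega-S_j\omega=dK_j\omega+K_jd\omega.
\end{equation}

We claim that $S_j\omega\to\omega$ weakly in $L^p$ for every $\omega\in L^p\Lambda^k$. Call $\omega\in\A^k$ \emph{good} if $\int S_j\omega\wedge\eta\to\int\omega\wedge\eta$ for all $\eta\in\A^{n-k}$. The constant $1$ is good, since $S_j1=1$. If $\omega$ is good, then so is $d\omega$, by \eqref{E:step} and \eqref{E:weak}. If $\omega$ is good and $f$ is Lipschitz, then $f\omega$ is good. Indeed, \eqref{E:Ibound} applied to $(f-f(x))\omega$ shows that
\[
|S_j(f\omega)(x)-f(x)S_j\omega(x)|\leq Cr_j\,\mathrm{LIP}(f)\,\|\omega\|_{L^\infty},
\]
where $\mathrm{LIP}(f)$ is the Lipschitz constant. Since $\A^{k+1}$ is spanned by the forms $f\,d\omega$ with $\omega\in\A^k$, all Lipschitz forms are good. For $\omega\in\A^k$ the forms $S_j\omega$ are uniformly bounded and $\A^{n-k}$ is dense in $L^1$, so the convergence holds against all $\eta\in L^1$. The claim follows, because $\A^k$ is dense in $L^p$ and the $S_j$ are uniformly bounded on $L^p$.

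Now let $\omega$ and its weak derivative be in $L^p$. The pairs $(S_j\omega,dS_j\omega)$ belong to the graph of $d$ on $\A^k$ and converge weakly to $(\omega,d\omega)$. A closed subspace is weakly closed, so $\omega\in\D_p^k$. The converse inclusion is clear. Summing \eqref{E:step} from $j$ to $J-1$ gives
\[
d\sum_{i=j}^{J-1}K_i\omega=S_J\omega-S_j\omega-\sum_{i=j}^{J-1}K_id\omega.
\]
Letting $J\to\infty$, we see that $T_j\omega$ has the weak derivative $\omega-S_j\omega-T_jd\omega\in L^p$.
\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:hodge}}

\begin{proof}[Proof of Theorem \ref{T:main}]
Part (i) was proved in Section \ref{S:stokes}.

(ii) Choose $j\geq j_0$ with $r_{j+1}<r\leq r_j$. On $B(x,r)$ the operator $W_j$ involves only vertices from the set $V_*=V_j\cap B(x,3r_j)$, and every tuple in $V_*$ belongs to $\Sigma$. Fix $v_*\in V_*$. For tuples $\sigma$ in $V_*$ put
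\[
e(\sigma)=I\omega(v_*,\sigma),\qquad e'(\sigma)=Id\omega(v_*,\sigma),
\]
and extend both cochains by zero. Let $k\geq1$. Since $Id\omega=\delta I\omega$, we have $I\omega=\delta e+e'$ on the tuples in $V_*$. Thus $S_j\omega=dW_je+W_je'$ on $B(x,r)$. With $\beta=T_j\omega+W_je$, formula \eqref{E:homotopy} becomes
\[
\omega-d\beta=T_jd\omega+W_je'\quad\text{on }B(x,r).
\]
For $k=0$ the same holds with the constant $I\omega(v_*)$ in place of $d\beta$. On $B(x,r)$ the form $T_jd\omega$ depends only on the restriction of $d\omega$ to $B(x,Cr)$, so it is estimated by \eqref{E:Tbound}. By \eqref{E:WHbound} and \eqref{E:Ibound} we have $|W_je'|\leq Cr^{1-n}\int_{B(x,Cr)}|d\omega|\,d\mu$. H\"older's inequality now gives \eqref{E:local}.

(iii) The set $V_{j_0}$ has at most $C$ points. The equation $\delta e=Id\omega$ in $C^{k+1}(V_{j_0},4r_{j_0})$ is solved by $I\omega$. By (F) it has a solution with $\|e\|\leq C\|d\omega\|_{L^1}$. The form $\eta=dT_{j_0}\omega+W_{j_0}(I\omega-e)$ is closed, and $\omega-\eta=T_{j_0}d\omega+W_{j_0}e$. Apply \eqref{E:Tbound} and \eqref{E:WHbound}.

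(iv) For open $U\subset X$ let $\D^k(U)$ consist of the forms $\omega$ on $U$ such that $f\omega\in\D_p^k$ for every Lipschitz function $f$ with compact support in $U$. Multiplication by Lipschitz functions preserves $\D_p^k$, and $d$ is local. So these spaces form a complex of fine sheaves, with global sections $\D_p^*$. If a section is closed near $x$, we multiply it by a cut-off function and apply (ii) on a small ball. It follows that the section is exact near $x$ if $k\geq1$, and constant near $x$ if $k=0$. The complex is thus a fine resolution of the constant sheaf $\R$, and its global sections compute $H^*(X;\R)$, see \cite[Chapter 5]{Wa83}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hodge}]
By Theorem \ref{T:main} (iii) with $p=q=2$, the operator $d$ has closed range in every degree. The orthogonal decomposition and the isomorphism $\ker\Delta_k\cong\ker d/\im d$ are then standard facts about Hilbert complexes \cite{BL92}. By Theorem \ref{T:main} (iv) this quotient is the finite dimensional space $H^k(X;\R)$.

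For $0\leq k\leq n-1$ let $E^k$ be the orthogonal complement of $\ker d$ in $L^2\Lambda^k$. Let $\nu_1^k\leq\nu_2^k\leq\dots$ be the min-max values of $\|d\omega\|^2_{L^2}/\|\omega\|^2_{L^2}$ on $E^k\cap\D_2^k$. By polar decomposition, the restriction of $\Delta_k$ to $(\ker\Delta_k)^\perp$ is unitarily equivalent to the direct sum of the operators $d^*d$ on $E^k$ and on $E^{k-1}$. One summand is absent if $k=0$ or $k=n$. It therefore suffices to show that $\nu_i^k$ is comparable to $i^{2/n}$.

\emph{Lower bound.} Theorem \ref{T:main} (iii) gives $\nu_1^k\geq1/C$. Let $\omega\in E^k\cap\D_2^k$ satisfy $S_j\omega=0$. Since $\omega$ is orthogonal to $dT_j\omega$, formulas \eqref{E:homotopy} and \eqref{E:Tbound} give
\[
\|\omega\|_{L^2}^2=\langle\omega,T_jd\omega\rangle\leq Cr_j\|\omega\|_{L^2}\|d\omega\|_{L^2}.
\]
The condition $S_j\omega=0$ has codimension at most $Cr_j^{-n}$. Hence $\nu_i^k\geq r_j^{-2}/C$ whenever $i>Cr_j^{-n}$ and $j\geq j_0$. Together with the bound for $\nu_1^k$ this gives $\nu_i^k\geq i^{2/n}/C$ for all $i$. In particular the spectrum is discrete.

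\emph{Upper bound.} Let $v\in V_j$, $j\geq j_0$. The form $\phi(v)=W_{j+m}u(v)$ has integral $1$ and consists of at most $C$ terms with bounded coefficients. Selecting one of them, we find functions $f_0,\dots,f_n$ with values in $[0,1]$, Lipschitz constants at most $C/r_j$ and supports in $B(v,Cr_j)$, such that $|\int f_0\,df_1\wedge\dots\wedge df_n|\geq1/C$. Put
\[
\omega_v=f_0\,df_1\wedge\dots\wedge df_k,\qquad\eta_v=\pm df_{k+1}\wedge\dots\wedge df_n,
\]
with the sign chosen so that $\int\omega_v\wedge\eta_v\geq1/C$. Note that $\eta_v\in d\A^{n-k-1}$.

Choose at least $r_j^{-n}/C$ points $v\in V_j$ for which the balls $B(v,Cr_j)$ are disjoint. For a real vector $a=(a_v)$ let $\omega=\sum a_v\omega_v$ and $\eta=\sum a_v\eta_v$. Then
\[
\|d\omega\|_{L^2}^2\leq C|a|^2r_j^{n-2k-2},\qquad\|\eta\|_{L^2}^2\leq C|a|^2r_j^{2k-n}.
\]
For every closed $\alpha\in L^2\Lambda^k$ we have $\int(\omega-\alpha)\wedge\eta=\int\omega\wedge\eta\geq|a|^2/C$, by \eqref{E:weak}. It follows that
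\[
\dist(\omega,\ker d)^2\geq|a|^2r_j^{n-2k}/C.
\]
The orthogonal projections of the forms $\omega$ to $E^k$ thus form a space of dimension at least $r_j^{-n}/C$, on which the Rayleigh quotient is at most $Cr_j^{-2}$. Given $i$, we take the smallest $j\geq j_0$ for which this lower bound on the dimension is at least $i$, and obtain $\nu_i^k\leq Ci^{2/n}$.
\end{proof}

\end{document}
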